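\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\Remarks{\medskip\noindent{\bf Remarks: }}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator*{\av}{av}

\begin{document}

\title[Kac's spectral gap for soft and Coulomb potentials]
{The spectral gap of Kac's master equation for soft potentials and Coulomb interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We decide Kac's spectral gap conjecture in dimension three for all inverse
power-law interactions, with or without angular cutoff, and for Landau
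collisions. Let $\gamma$ be the homogeneity of the collision kernel and $2s$ the
order of its angular singularity. The gap of the $N$-particle master equation
stays away from zero if and only if $\gamma+2s\ge0$. Below this threshold we
prove a weighted coercivity estimate with a constant independent of $N$, and we
show that the gap is asymptotic to an explicit multiple of $N^{(\gamma+2s)/2}$.
For Coulomb interactions at unit temperature it is asymptotic to $3/(4\sqrt N)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

The subject of this paper is the relaxation rate of Kac's stochastic gas when
the collision kernel decreases with the relative velocity. We find how this rate
depends on the number of particles. We begin by describing the models and the
question.

\subsection{The models}
The state of a gas of $N\ge2$ particles is a point of
\[
\Sigma_N=\Big\{V=(v_1,\dots,v_N)\in(\R^3)^N:\ \sum_i v_i=0,\ \sum_i|v_i|^2=3N\Big\}.
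\]
We write $\mu$ for the uniform probability measure on this sphere, $\|\cdot\|$
for the norm of $L^2(\mu)$, and $\Var$ for the variance. Let $r_{ij}=|v_i-v_j|$
and $\omega_{ij}=(v_i-v_j)/r_{ij}$. A collision of the pair $(i,j)$ with
parameter $\sigma\in\Sp$ leads to the state $V^{ij,\sigma}$ in which $v_i,v_j$
are replaced by
\[
v_i'=\frac{v_i+v_j}2+\frac{r_{ij}}2\,\sigma,\qquad
v_j'=\frac{v_i+v_j}2-\frac{r_{ij}}2\,\sigma .
\]
These states form the {\em collision sphere} of the pair. Conditionally on the
other velocities, $\mu$ is uniform on it. We denote this conditional expectation
by $P_{ij}$.

Given an operator $A$ on $\Sp$, let $A_{ij}F(V)$ be the value at $\omega_{ij}$ of
$A$ applied to $\sigma\mapsto F(V^{ij,\sigma})$. The {\em master equation} is
\[
\partial_tF=L_NF,\qquad L_N=-\frac1N\sum_{i<j}r_{ij}^\gamma\,A_{ij}.
\]
For {\em Boltzmann collisions},
\[
Af(\omega)=\mathrm{p.v.}\int_{\Sp}b(\theta)\,\big[f(\omega)-f(\sigma)\big]\,d\sigma,
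\qquad\cos\theta=\omega\cdot\sigma,
\]
where $b\ge0$ and $d\sigma$ is the surface measure. For {\em Landau collisions},
$A=-4\Delta_{\Sp}$, which means that
\[
L_N=\frac1N\sum_{i<j}(\nabla_i-\nabla_j)\cdot r_{ij}^{\gamma+2}
(\mathrm{Id}-\omega_{ij}\otimes\omega_{ij})(\nabla_i-\nabla_j).
\]
The Landau case with $\gamma=-3$ describes Coulomb interactions. It is known as
the Balescu--Prigogine master equation \cite{KL}.

\subsection{The spectral gap}
The Dirichlet form of $-L_N$ is
\[
D_N(F)=\frac1N\sum_{i<j}\int r_{ij}^\gamma\,F\,A_{ij}F\,d\mu\ge0 .
\]
Under the assumptions below it is finite on smooth functions, and $e^{tL_N}$
denotes the Markov semigroup of its closure. The spectral gap is
\[
\Delta_N=\inf\big\{D_N(F):\ F\in C^\infty(\Sigma_N),\ \Var F=1\big\}.
\]
Restricting to functions invariant under permutations of the particles defines
$\Delta_N^{\rm sym}\ge\Delta_N$. For a given kernel, {\em Kac's conjecture}
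\cite{Kac} is the statement that the gap stays away from zero as $N\to\infty$.

\subsection{Assumptions on the collision kernel}
We take $\gamma\in[-3,1]$ and assume one of the following. Each case defines an
exponent $s\in[0,1]$ and a constant $\beta>0$.
\begin{itemize}
\item {\em Angular cutoff.} The function $b$ is bounded and
$\int_0^{\pi/2}b\,d\theta>0$. We set $s=0$ and $\beta=\int_{\Sp}b\,d\sigma$.
\item {\em Long-range interactions.} For some $s\in(0,1)$, the function
$\theta^{2+2s}b(\theta)$ is bounded on $(0,\pi]$ and tends to some $b_0>0$ as
$\theta\to0$. We set $\beta=\pi\,\Gamma(1-s)\,b_0/(32^s s)$.
\item {\em Landau collisions.} We set $s=1$ and $\beta=1/2$.
\end{itemize}
In all cases we write
\[
\kappa=\gamma+2s .
\]
A repulsive potential proportional to the power $-p$ of the distance, with $p>1$,
gives $\gamma=1-4/p$ and $s=1/p$ (see \cite{Ce}). Thus $\kappa=1-2/p$. The cases
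$\gamma>0$, $\gamma=0$ and $\gamma<0$ are called hard potentials, Maxwell
molecules and soft potentials.

\subsection{Motivation}
For Kac's original model with scalar velocities, the conjecture was proved by
Janvresse \cite{J}, and the gap was computed in \cite{CCL03,Ma}. Carlen, Carvalho
and Loss \cite{CCL03} also treated Maxwell molecules in dimension three. Carlen,
Geronimo and Loss \cite{CGL} then found the sharp inequality (see
\cite[Section~2.3]{Cap} for this normalization)
\begin{equation}\label{max}
\Var F\le\frac3N\sum_{i<j}\|F-P_{ij}F\|^2,\qquad F\in L^2(\mu),\quad N\ge2 .
\end{equation}
By translation and dilation, it holds for all values of the total momentum and
energy. Hard potentials were settled by Carlen, Carvalho and Loss, in
\cite{CCL14} for scalar velocities and in \cite{CCL20} for the present model.
Their result is that for $\gamma\in(0,2]$ and all $N\ge2$,
\begin{equation}\label{hard}
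\Var F\le\frac{C_\gamma}N\sum_{i<j}\int r_{ij}^\gamma\,(F-P_{ij}F)^2\,d\mu .
\end{equation}

These results cover $\gamma\ge0$, that is $p\ge4$. For $\gamma<0$, inserting the
smallest value of $r_{ij}^\gamma$ in \eqref{max} gives
$\Delta_N\ge cN^{\gamma/2}$, and we know of no better lower bound in the
literature. In the Coulomb case this is $cN^{-3/2}$. Kiessling and Lancellotti
\cite{KL} studied that case. They showed that the gap is positive for each $N$
and reported that it vanishes as $N\to\infty$. Propagation of chaos for soft
potentials has been proved recently \cite{FW,T,FM}, but those results concern the
limit $N\to\infty$ at fixed time.

For the linearized one-particle operators the picture is complete. Caflisch
\cite{Caf} showed that soft potentials with cutoff have no gap. Mouhot \cite{Mo}
obtained explicit weighted coercivity estimates by a reduction to Maxwell
molecules. The optimal weight is $(1+|v|^2)^{\kappa/2}$, so that there is a gap
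exactly when $\kappa\ge0$; see \cite{Guo,Mo} for the Landau operator and
\cite{MS,GS,AMUXY} for the Boltzmann operator. These estimates correspond to the
limit $N\to\infty$ for functions $F=\sum_ih(v_i)$ with $h$ fixed. They do not
bound $\Delta_N$ from below.

Here we carry the reduction of \cite{Mo} over to the $N$-particle system. This
gives
\begin{itemize}
\item Kac's conjecture in the range $-2s\le\gamma<0$;
\item a weighted substitute for it when $\gamma<-2s$;
\item the asymptotic value of the gap when $\gamma<-2s$, including the constant.
\end{itemize}

\subsection{Statements of the results}
Throughout, $c$ and $C$ are positive constants that depend only on $\gamma$ and
$A$, unless another dependence is indicated.

\begin{theorem}[Lower bound on the gap]\label{th:gap}
For every $N\ge2$,
\[
\Delta_N\ge c\,N^{\min\{\kappa,0\}/2}.
\]
In particular Kac's conjecture holds when $\gamma+2s\ge0$.
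\end{theorem}

\begin{theorem}[Coercivity below the threshold]\label{th:coer}
Assume $\kappa<0$. For every $N\ge2$ and every smooth $F$ with $\int F\,d\mu=0$,
\begin{equation}\label{coer}
D_N(F)\ge c\int F^2\,\Big(\log N+\max_i|v_i|^2\Big)^{\kappa/2}d\mu .
\end{equation}
Consequently, for every bounded $F$ with $\int F\,d\mu=0$ and every $t\ge0$,
\begin{equation}\label{relax}
\|e^{tL_N}F\|\le C\,\|F\|_\infty
\exp\Big(-c\min\big\{t\,(\log N)^{\kappa/2},\ t^{2/(2-\kappa)}\big\}\Big).
\end{equation}
\end{theorem}

\Remarks

1. For $\gamma\le0$ the proofs of these two theorems are constructive. The only
earlier result that they use is \eqref{max}.
\smallskip

2. In the Coulomb case, \eqref{relax} says that bounded observables relax within
a time of order $\sqrt{\log N}$, and that they decay at least like
$\exp(-ct^{2/3})$ once $t\ge(\log N)^{3/2}$. The exponent $2/3$ is the one found
by Strain and Guo \cite{SG} for the Landau equation.
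\medskip

\begin{theorem}[Asymptotics of the gap below the threshold]\label{th:asym}
Assume $\kappa<0$. Then
\[
\lim_{N\to\infty}N^{-\kappa/2}\Delta_N=\lim_{N\to\infty}N^{-\kappa/2}\Delta_N^{\rm sym}
=C_*:=\beta\inf_{0<x<1}\frac{(3x)^{\kappa/2}}{(1-x)^s}.
\]
In particular, for the Balescu--Prigogine master equation,
\[
\Delta_N\sim\Delta_N^{\rm sym}\sim\frac3{4\sqrt N}.
\]
\end{theorem}

\Remarks

1. By Theorems \ref{th:gap} and \ref{th:asym}, Kac's conjecture holds if and only
if $\gamma+2s\ge0$. For inverse power laws without cutoff this means $p\ge2$. For
$1<p<2$ the gap has order $N^{1/2-1/p}$. It also follows that the exponent
$\kappa/2$ in \eqref{coer} cannot be increased.
\smallskip

2. The trial functions that give $C_*$ describe one particle carrying a fraction
$x$ of the total energy, in a Maxwellian bath of temperature $1-x$. The best
fraction is $x=\kappa/\gamma$, understood as a limit if $s=0$. For Coulomb
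interactions it is $1/3$.
\smallskip

3. The sharp lower bound uses a compactness argument, so we obtain no rate in
Theorem \ref{th:asym}. Both bounds are proved independently of \cite{KL}, and we
have not compared numerical constants with that paper.

\subsection{Dependence on the equilibrium}
Suppose that the constraints are $\sum_iv_i=N\bar v$ and
$\sum_i|v_i-\bar v|^2=3NT$. The map $v_i\mapsto(v_i-\bar v)/\sqrt T$ commutes with
the collisions and multiplies all the rates by the same factor. The gap is
therefore $T^{\gamma/2}\Delta_N$.

\subsection{Method of proof}
From \cite{Mo} we take two ideas. The first is to cut the Dirichlet form into
dyadic velocity scales and to use the gap for Maxwell molecules on each scale.
The second is to prove the sharp estimate up to a remainder, and to absorb the
remainder by a weaker gap. As in \cite{MS}, the gain of weight comes from
deviation angles of order $1/r_{ij}$.

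The new step is to match each energy scale $n$ with a subsystem of $n$ particles
chosen at random. Such a subsystem can absorb an energy $n$ in collisions of
bounded momentum transfer. This yields a Hardy inequality with a remainder of
size $e^{-cn}$. The crude gap of the subsystem given by \eqref{max} is polynomial
in $n$, which is more than enough to absorb the remainder.

For Theorem \ref{th:asym}, the coercivity estimates show that a slow mode lives
on states made of a few very fast particles and a Maxwellian bath. The collision
sphere of a fast particle and a bath particle is almost flat, and the cost of
these collisions can be computed exactly.

Several of our tools are classical. Chains of intermediate collisions were used
in \cite{BM}, and averages over subsystems of fixed size in \cite{Cap}. The Hardy
inequality is obtained from a Lyapunov function as in \cite{BBCG}, with an
exponential localization in the manner of Agmon \cite{Ag}.

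\subsection{Plan of the paper}
Theorems \ref{th:gap} and \ref{th:coer} are proved in Section \ref{sec:coer}.
Section \ref{sec:asym} studies collisions at large relative velocity and then
proves the upper and lower bounds of Theorem \ref{th:asym}.

\section{The coercivity estimates}\label{sec:coer}

We write $\jb r=(1+r^2)^{1/2}$, $x_i=|v_i|^2/3$ and $e_{ij}=x_i+x_j$. Thus
$\sum_ix_i=N$ and $r_{ij}^2\le6e_{ij}$. Both $r_{ij}$ and $e_{ij}$ are constant
on the collision spheres of $(i,j)$. A {\em dyadic} integer is a power of $2$
that is at least $64$.

\subsection{Estimates on one collision sphere}
Let $f$ be bounded and measurable on $\Sp$. For $\theta\in[0,\pi]$ put
\[
m_f(\theta)=\int_{SO(3)}\big[f(R\omega)-f(R\sigma)\big]^2dR,
\]
where $dR$ is the Haar probability measure and $\omega,\sigma$ are any two points
at angle $\theta$. For smooth $f$ let $q(f)=\frac1{4\pi}\int_{\Sp}f\,Af\,d\sigma$.
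In the Boltzmann and Landau cases respectively,
\[
q(f)=\pi\int_0^\pi b(\theta)\,m_f(\theta)\sin\theta\,d\theta,\qquad
q(f)=8\lim_{\theta\to0}\frac{m_f(\theta)}{\theta^2}.
\]

\begin{lemma}\label{lem:chain}
For $0<\theta\le\pi/2$ and $0<\varphi\le\pi$,
\begin{equation}\label{chain}
m_f(\varphi)\le4\max\{1,\varphi/\theta\}^2\,m_f(\theta).
\end{equation}
If $f$ is smooth and $0<\delta\le1$, then $q(f)\ge c\,\delta^{-2s}m_f(\delta)$.
\end{lemma}

\begin{proof}
Two points at angle at most $2\theta$ are both at angle exactly $\theta$ from
some third point. Hence two points at angle $\varphi$ are joined by $2k$ steps of
angle $\theta$, where $k=\lceil\varphi/(2\theta)\rceil\le\max\{1,\varphi/\theta\}$.
Rotating this chain and using the triangle inequality in $L^2(SO(3))$ gives
\eqref{chain}.

In particular $m_f(\theta)\ge\frac14\min\{1,\theta/\delta\}^2m_f(\delta)$ for
$\theta\le\pi/2$. We insert this in the formula for $q(f)$. If $s=1$ the claim
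follows at once. If $s=0$ we use $\min\{1,\theta/\delta\}\ge\min\{1,\theta\}$. If
$0<s<1$, we choose $\theta_0\le1$ such that
$b(\theta)\ge\frac12b_0\theta^{-2-2s}$ on $(0,\theta_0]$, and we integrate over
$\theta\le\theta_0\delta$.
\end{proof}

For a bounded measurable $F$ on $\Sigma_N$ define
\[
g_{ij}(F)(V)=m_f\big(1/\jb{r_{ij}}\big),\qquad f(\sigma)=F(V^{ij,\sigma}).
\]
This function is constant on the collision spheres of $(i,j)$. It measures the
variation of $F$ in collisions of bounded momentum transfer. The variance of $f$
on $\Sp$ is half an average of values of $m_f$, so \eqref{chain} gives
\begin{equation}\label{crude}
P_{ij}\big[(F-P_{ij}F)^2\big]\le2\pi^2\jb{r_{ij}}^2g_{ij}(F).
\end{equation}
If $\gamma\le0$, then $r^\gamma\ge\jb r^\gamma$, and Lemma \ref{lem:chain} gives
for smooth $F$
\begin{equation}\label{gD}
\frac1N\sum_{i<j}\int\jb{r_{ij}}^\kappa g_{ij}(F)\,d\mu\le C\,D_N(F).
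\end{equation}

\subsection{Hard potentials}
By Lemma \ref{lem:chain} with $\theta=\delta=1$, the variance of $f$ on $\Sp$ is
at most $Cq(f)$. For $\gamma>0$, Theorem \ref{th:gap} therefore follows from
\eqref{hard}.

\subsection{Soft potentials and Maxwell molecules}
We prove the following comparison of Dirichlet forms.

\begin{proposition}\label{prop:comp}
Assume $\gamma\le0$. For every $N\ge2$ and every smooth $F$,
\[
\frac1N\sum_{i<j}\int(1+e_{ij})^{\kappa/2}\,(F-P_{ij}F)^2\,d\mu\le C\,D_N(F).
\]
\end{proposition}

Since $e_{ij}\le N$, this proposition and \eqref{max} imply Theorem \ref{th:gap}
for $\gamma\le0$. Its proof has three steps. For $I\subset\{1,\dots,N\}$ let
$P_I$ be the conditional expectation given $(v_k)_{k\notin I}$, and let
\[
\Omega_I=\Big\{\sum_{k\in I}x_k\le4|I|\Big\},\qquad
J_n=\big\{r\ge0:\ n/50\le\jb r^2\le25n\big\}.
\]
The event $\Omega_I$ is determined by $(v_k)_{k\notin I}$.
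\smallskip

\noindent{\bf Step 1.} We prove the Hardy inequality for one energetic particle
in a subsystem.

\begin{lemma}\label{lem:hardy}
There are absolute constants $c_0,C>0$ with the following property. If
$|I|=n\ge64$, $i\in I$, and $H$ is bounded and measurable, then
\begin{multline*}
\int_{\Omega_I}\one_{\{x_i\ge n/2\}}H^2\,d\mu
\le\frac C{n-1}\sum_{k\in I\setminus\{i\}}\int\one_{J_n}(r_{ik})\,g_{ik}(H)\,d\mu\\
+Ce^{-c_0n}\int_{\Omega_I}H^2\,d\mu .
\end{multline*}
\end{lemma}

\begin{proof}
Let $k\in I\setminus\{i\}$. On a collision sphere of $(i,k)$, the energy $x_k$ is
an affine function of $\sigma$. Hence $\mathcal C=\{x_k\le12\}$ is a spherical
cap, possibly empty or the whole sphere. Define a Markov kernel $Q_k$ as follows.
A state in $\mathcal C$ jumps to a uniform point of $\mathcal C$, and any other
state stays where it is. This defines $Q_k$ almost everywhere. It is reversible
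for $\mu$ and preserves $\Omega_I$.

Let $Q=\frac1{n-1}\sum_kQ_k$. We write $\E$ for integration against the symmetric
measure $\one_{\Omega_I}(V)\,\mu(dV)\,Q(V,dV')$, and a prime for evaluation at
$V'$. Under $Q_k$ we have $x_i'-x_i=x_k-x_k'$, so $|x_i'-x_i|\le12$.

We first compute the drift of $x_i$ when $x_i>12$. Suppose $x_k\le12$. By
Archimedes' theorem, the energy of particle $k$ at a uniform point of the
collision sphere is uniformly distributed on an interval
$[y_-,y_+]\subset[0,\infty)$. This interval contains $x_k$ and $x_i$, which are
the values at $\sigma=\pm\omega_{ik}$. Under $Q_k$, the energy $x_k'$ is therefore
uniform on $[y_-,12]$, and its mean is at least $6$. This gives
\[
Q_kx_i-x_i\le x_k-6 .
\]
The same inequality holds if $x_k>12$, because its left side is then zero. On
$\Omega_I$ the average of $x_k$ over $k\in I\setminus\{i\}$ is at most
$4n/(n-1)\le5$. Thus $Qx_i-x_i\le-1$ on $\Omega_I\cap\{x_i>12\}$.

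Let $W=\exp(x_i/288)$ and $\lambda=1/576$. Since $e^t\le1+t+t^2$ for $|t|\le1$, we
have $QW\le(1-\lambda)W$ on the same set. Let $u$ be bounded and vanish on
$\{x_i\le12\}$. From $2uu'\le u^2W'/W+u'^2W/W'$ and symmetry we get
$\E[uu']\le(1-\lambda)\E[u^2]$, that is
\begin{equation}\label{lyap}
2\lambda\,\E[u^2]\le\E[(u'-u)^2].
\end{equation}

Define $a>0$ by $4(e^{12a}-1)^2=\lambda$, and set
\[
\psi=\exp\big(a\min\{0,x_i-n/2\}\big),\qquad\delta=e^{-an/4},\qquad
\chi=(\psi-\delta)_+ .
\]
The function $\chi$ vanishes for $x_i\le n/4$, and $n/4>12$. So we may take
$u=\chi H$ in \eqref{lyap}. We have $u'-u=\chi'(H'-H)+(\chi'-\chi)H$ and
\[
|\chi'-\chi|\le(e^{12a}-1)\,\psi\le(e^{12a}-1)(\chi+\delta).
\]
It follows that
\[
2\lambda\,\E[u^2]\le2\,\E[\chi'^2(H'-H)^2]+\lambda\,\E[u^2]+\lambda\delta^2\,\E[H^2].
\]
Since $\one_{\{x_i\ge n/2\}}\le2\chi^2+2\delta^2$, we obtain
\begin{equation}\label{hardyQ}
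\E\big[\one_{\{x_i\ge n/2\}}H^2\big]
\le\frac4\lambda\,\E\big[\one_{\{x_i'>n/4\}}(H'-H)^2\big]+4\delta^2\,\E[H^2].
\end{equation}

It remains to bound the first term on the right. A collision sphere of $(i,k)$
contributes to it only if it lies in $\Omega_I$ and contains a point where
$|v_k|\le6$ and $|v_i|^2>3n/4$. Then $r=r_{ik}$ satisfies $r^2\le24n$ and
$3n/4\le(r+6)^2\le37\jb r^2$, so $r\in J_n$.

On such a sphere let $d$ be the angular diameter of $\mathcal C$. Two points of
$\mathcal C$ satisfy $\frac r2|\sigma-\tilde\sigma|\le12$. Hence
$d\le\min\{\pi,12\pi/r\}$ and $d\jb r\le13\pi$. A cap of angular radius $d$ has
at most four times the area of $\mathcal C$. Let $f$ be the restriction of $H$ to
the sphere and $\nu$ the uniform probability measure on $\Sp$. We enlarge
$\mathcal C\times\mathcal C$ to the set of pairs at angle at most $d$, and use
\eqref{chain}:
\[
\frac1{\nu(\mathcal C)}\iint_{\mathcal C\times\mathcal C}
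[f(\sigma)-f(\omega)]^2\,d\nu\,d\nu
\le4\sup_{\varphi\le d}m_f(\varphi)\le16\,(13\pi)^2g_{ik}(H).
\]
We integrate over the spheres and average over $k$. Then \eqref{hardyQ} gives the
lemma with $c_0=a/2$.
\end{proof}

\noindent{\bf Step 2.} We place each pair of energy about $n$ in a random
subsystem of size $n$. For dyadic $n\le N$ let
\[
S_n=\frac1N\sum_{i<j}\int\one_{\{n\le e_{ij}<2n\}}(F-P_{ij}F)^2\,d\mu .
\]
The symbol $\av$ denotes the uniform average over the sets $I$ of cardinality $n$
that contain the indicated indices.

Fix $V$ with $n\le e_{ij}<2n$. The average of $\sum_{k\in I\setminus\{i,j\}}x_k$
over $I\ni i,j$ is $(n-2)(N-e_{ij})/(N-2)\le n$. By Markov's inequality,
\begin{equation}\label{markov}
\av_{I\ni i,j}\one_{\Omega_I}(V)\ge\frac12 .
\end{equation}
Let $H_I=F-P_IF$. For $i,j\in I$ we have $F-P_{ij}F=H_I-P_{ij}H_I$ and
$g_{ij}(H_I)=g_{ij}(F)$. The set $\Omega_I\cap\{n\le e_{ij}<2n\}$ is a union of
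collision spheres of $(i,j)$. So the integral of $(F-P_{ij}F)^2$ over this set is
at most that of $H_I^2$. Moreover, on this set $x_i\ge n/2$ or $x_j\ge n/2$. With
\eqref{markov} this yields
\begin{align}
S_n&\le\frac2N\sum_{i\ne j}\av_{I\ni i,j}\int_{\Omega_I}\one_{\{x_i\ge n/2\}}H_I^2\,d\mu\notag\\
&\le2\sum_i\av_{I\ni i}\int_{\Omega_I}\one_{\{x_i\ge n/2\}}H_I^2\,d\mu .\label{Sn}
\end{align}

\noindent{\bf Step 3.} We apply Lemma \ref{lem:hardy} to $H_I$ and control its
remainder by the Maxwellian gap of the subsystem. On $\Omega_I$ we have
$\jb{r_{kl}}^2\le25n$ for all $k,l\in I$. We use \eqref{max} for the $n$ particles
of $I$, conditionally on the others, and then \eqref{crude}:
\[
\int_{\Omega_I}H_I^2\,d\mu\le C\sum_{\substack{k,l\in I\\k<l}}
\int\one_{\{\jb{r_{kl}}^2\le25n\}}\,g_{kl}(F)\,d\mu .
\]
For any symmetric array $(a_{kl})$ one has
\begin{align}
\sum_i\av_{I\ni i}\frac1{n-1}\sum_{k\in I\setminus\{i\}}a_{ik}
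&=\frac2{N-1}\sum_{k<l}a_{kl},\label{count}\\
\sum_i\av_{I\ni i}\sum_{k,l\in I,\ k<l}a_{kl}&=\frac{n(n-1)}{N-1}\sum_{k<l}a_{kl}.\notag
\end{align}
Therefore \eqref{Sn} and Lemma \ref{lem:hardy} give
\[
S_n\le\frac CN\sum_{k<l}\int\Big[\one_{J_n}(r_{kl})
+n^2e^{-c_0n}\one_{\{\jb{r_{kl}}^2\le25n\}}\Big]g_{kl}(F)\,d\mu .
\]
A given $r$ lies in $J_n$ for at most $11$ dyadic values of $n$, all comparable
to $\jb r^2$. Hence, whatever the sign of $\kappa$,
\begin{equation}\label{dyadic}
\sum_{n\ {\rm dyadic}}n^{\kappa/2}\Big[\one_{J_n}(r)
+n^2e^{-c_0n}\one_{\{\jb r^2\le25n\}}\Big]\le C\jb r^\kappa .
\end{equation}
By \eqref{gD} we conclude that $\sum_nn^{\kappa/2}S_n\le CD_N(F)$. In the
remaining region $e_{ij}<64$ the relative velocity is bounded, and \eqref{crude}
and \eqref{gD} apply directly. This proves Proposition \ref{prop:comp}, and with
it Theorem \ref{th:gap}.

\subsection{The weighted estimate}
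We now prove Theorem \ref{th:coer}. Let $\kappa<0$, so that $\gamma<0$.
\smallskip

\noindent{\bf Step 1.} We estimate $F$ on the states that contain an energetic
particle. Let $n\le N$ be dyadic. If $n\le x_i<2n$, Markov's inequality gives
$\av_{I\ni i}\one_{\Omega_I}\ge1/2$ as in \eqref{markov}. Lemma \ref{lem:hardy}
with $H=F$, together with \eqref{count}, then shows that for any smooth $F$,
\[
\sum_i\int\one_{\{n\le x_i<2n\}}F^2\,d\mu
\le\frac CN\sum_{k<l}\int\one_{J_n}(r_{kl})\,g_{kl}(F)\,d\mu+CNe^{-c_0n}\|F\|^2 .
\]
For $n>N$ the left side is zero. Taking $F=1$ and summing over $n$ gives, for
every dyadic $n$,
\begin{equation}\label{prob}
\mu\big(\max_ix_i\ge n\big)\le CNe^{-c_0n}.
\end{equation}

Now let $\int F\,d\mu=0$. Let $n_0$ be the smallest dyadic integer with
$Ne^{-c_0n_0}\le N^{\kappa/2}$; then $n_0\le C\log N$. We multiply the estimate
for $F$ by $n^{\kappa/2}$ and sum over $n\ge n_0$. The first term is bounded by
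\eqref{dyadic} and \eqref{gD}. The second is at most $CN^{\kappa/2}\|F\|^2$, which
is bounded by Theorem \ref{th:gap}. Hence
\begin{equation}\label{tail}
\sum_i\int\one_{\{x_i\ge n_0\}}\,x_i^{\kappa/2}F^2\,d\mu\le C\,D_N(F).
\end{equation}
This controls the part of the integral in \eqref{coer} outside
$\Omega=\{\max_ix_i<2n_0\}$.
\smallskip

\noindent{\bf Step 2.} We apply \eqref{max} to the truncated function
$H=F\one_\Omega$. On a collision sphere with $e_{ij}<2n_0$, the function
$\one_\Omega$ is constant, so $|H-P_{ij}H|\le|F-P_{ij}F|$. On the other spheres we
bound the variance of $H$ by the mean of $H^2$. At a point of $\Omega$ with
$e_{ij}\ge2n_0$, one of $x_i,x_j$ lies in $[n_0,2n_0)$. Thus
\[
\Var H\le\frac3N\sum_{i<j}\int\one_{\{e_{ij}<2n_0\}}(F-P_{ij}F)^2d\mu
+3\sum_i\int\one_{\{n_0\le x_i<2n_0\}}F^2d\mu .
\]
By Proposition \ref{prop:comp} and \eqref{tail}, this is at most
$Cn_0^{-\kappa/2}D_N(F)$. By \eqref{prob} and Theorem \ref{th:gap},
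\[
\Big(\int H\,d\mu\Big)^2=\Big(\int_{\Omega^c}F\,d\mu\Big)^2
\le CN^{\kappa/2}\|F\|^2\le C\,D_N(F).
\]
Hence $\int_\Omega F^2d\mu\le C(\log N)^{-\kappa/2}D_N(F)$, which completes the
proof of \eqref{coer}.
\smallskip

\noindent{\bf Step 3.} We deduce \eqref{relax} by the usual splitting in velocity
\cite{Caf,SG}. By closure, \eqref{coer} holds on the whole form domain. By
\eqref{prob}, there is $C_1\ge1$ such that $\mu(\max_i|v_i|^2>R)\le Ce^{-cR}$ for
$R\ge C_1\log N$. Let $F$ have mean zero and $\|F\|_\infty\le1$. The semigroup
preserves both properties. So $y(t)=\|e^{tL_N}F\|^2$ satisfies, for $t>0$ and
such $R$,
\[
y'=-2D_N(e^{tL_N}F)\le-cR^{\kappa/2}\big(y-Ce^{-cR}\big).
\]
Thus $y(t)\le\exp(-ctR^{\kappa/2})+Ce^{-cR}$. The choice
$R=\max\{C_1\log N,\,t^{2/(2-\kappa)}\}$ gives \eqref{relax}.

\section{The asymptotics of the gap}\label{sec:asym}

In this section $\kappa<0$. We write $M_T$ for the centered Maxwellian
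probability measure on $\R^3$ with covariance $T\,\mathrm{Id}$, and also for its
density. We set $M_0=\delta_0$ and $u_T(v)=\exp(-|v|^2/(4T))$.

\subsection{Collisions at large relative velocity}
Let $G$ be a $C^2$ function on $\R^3$, bounded together with its derivatives up
to order two. Let $A_{r,\omega}G(v)$ be the value at $\omega$ of $A$ applied to
$\sigma\mapsto G(v+\frac r2(\sigma-\omega))$. With $r=r_{ij}$ and
$\omega=\omega_{ij}$ we have
\[
A_{ij}[G(v_i)]=A_{r,\omega}G(v_i),\qquad A_{ij}[G(v_j)]=A_{r,-\omega}G(v_j).
\]
The limit as $r\to\infty$ is an operator $\Lambda_\omega=\Lambda_{-\omega}$ that
acts in the plane $\omega^\perp$. We set $\Lambda_\omega G=\beta G$ if $s=0$, and
$\Lambda_\omega G=-\Delta_{\omega^\perp}G$ if $s=1$. If $0<s<1$ we set
\[
\Lambda_\omega G(v)=\frac{b_0}{4^s}\int_{\omega^\perp}
\Big[G(v)-\frac{G(v+y)+G(v-y)}2\Big]\frac{dy}{|y|^{2+2s}} .
\]

\begin{lemma}\label{lem:flat}
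{\rm(i)} One has $|A_{r,\omega}G|\le C\|G\|_{C^2}\,r^{2s}$ for $r\ge1$, and
$|A_{r,\omega}G|\le C\|G\|_{C^2}\,r$ for $r\le1$.

{\rm(ii)} Let $T$ range over a compact subset of $(0,\infty)$. Then
$r^{-2s}A_{r,\omega}u_T(v)\to\Lambda_\omega u_T(v)$ as $r\to\infty$, uniformly in
$(T,\omega,v)$. The limit is continuous in $(T,\omega,v)$, and it tends to $0$ as
$|v|\to\infty$, uniformly in $(T,\omega)$.

{\rm(iii)} For $T>0$ and $0\le T'\le T$,
\[
\int\frac{\Lambda_\omega u_T}{u_T}\,dM_{T'}
=\beta\Big(\frac{2T-T'}{T^2}\Big)^s\ge\beta\,T^{-s}.
\]
\end{lemma}

\begin{proof}
If $s=1$, then $A_{r,\omega}G=-r^2\Delta_{\omega^\perp}G+4r\,\omega\cdot\nabla G$.
Also $\Lambda_\omega u_T/u_T=1/T-|v^\perp|^2/(4T^2)$, where $v^\perp$ is the
projection of $v$ on $\omega^\perp$. All three claims follow.

If $s=0$, only the convergence in (ii) needs a comment. For any $R$, the set of
$\sigma$ with $|v+\frac r2(\sigma-\omega)|\le R$ has diameter at most $4R/r$.
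Since $b$ is bounded, the integral of $b\,u_T(v+\frac r2(\sigma-\omega))$ over
$\Sp$ tends to $0$ uniformly.

Let $0<s<1$. Parametrize $\sigma$ by the vector $y\in\omega^\perp$ that has length
$r\sin(\theta/2)$ and the direction of the projection of $\sigma$. Then
\[
\frac r2(\sigma-\omega)=\sqrt{1-|y|^2/r^2}\;y-\frac{|y|^2}r\,\omega,\qquad
d\sigma=\frac4{r^2}\,dy,\qquad|y|<r .
\]
The density of $r^{-2s}b\,d\sigma$ with respect to $dy$ is at most $C|y|^{-2-2s}$,
and it tends to $4^{-s}b_0|y|^{-2-2s}$. After averaging over $y$ and $-y$, the
increment of $G$ is at most $C\|G\|_{C^2}\min\{1,|y|^2+|y|^2/r\}$. This gives (i).
It also gives (ii) by dominated convergence, since for fixed $y$ the increments
of $u_T$ converge uniformly and vanish as $|v|\to\infty$.

For (iii), note that
\[
\frac{u_T(v+y)+u_T(v-y)}{2u_T(v)}=e^{-|y|^2/(4T)}\cosh\frac{y\cdot v}{2T}.
\]
The mean of this function under $M_{T'}$ is $e^{-a|y|^2}$, with
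$a=(2T-T')/(8T^2)$. Fubini's theorem applies because $1/u_T$ is integrable for
$M_{T'}$. We conclude with
\[
\int_{\R^2}\big(1-e^{-a|y|^2}\big)\frac{dy}{|y|^{2+2s}}=\frac{\pi\,\Gamma(1-s)}s\,a^s.
\qedhere
\]
\end{proof}

\subsection{The upper bound}
Fix $x\in(0,1)$ and set $T=1-x$. In this subsection $N$ is large and constants
may depend on $x$. Under $\mu$, the velocity $v_1$ has the density
\[
p_N(v)=c_N\Big(1-\frac{|v|^2}{3(N-1)}\Big)_+^{(3N-8)/2},\qquad c_N\to(2\pi)^{-3/2}.
\]
Given $v_1=v$, the other velocities are uniform on a sphere with mean velocity
$-v/(N-1)$ and temperature $T_v=\frac N{N-1}\big(1-\frac{|v|^2}{3(N-1)}\big)$. So
$(v_1,v_2)$ has the density
\[
p_N^{(2)}(v,w)=p_N(v)\,k_N(v,w),\qquad
k_N(v,w)=T_v^{-3/2}\,p_{N-1}\Big(\frac{w+v/(N-1)}{\sqrt{T_v}}\Big).
\]
The density $p^{(2)}_N$ is constant on collision spheres.

Fix a unit vector $e$ and a smooth $h\ge0$ supported in the unit ball with
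$\int h^2=1$. Put $v_0=\sqrt{3Nx}\,e$ and $\ell=N^{1/4}$. Our trial function is
\[
F(V)=\sum_i\phi(v_i),\qquad
\phi(v)=\frac{\ell^{-3/2}}{\sqrt{p_N(v)}}\;h\Big(\frac{v-v_0}\ell\Big).
\]
It is smooth and symmetric. Since $\phi\ge0$, we have $\|F\|^2\ge N$. By the
Cauchy--Schwarz inequality,
$(\int F\,d\mu)^2\le N^2\mu(|v_1-v_0|\le\ell)\le Ce^{-cN}$. Thus
$\Var F\ge N-o(1)$.

Let $H(v,w)=h((v-v_0)/\ell)\sqrt{k_N(v,w)}$, so that
$\phi(v)\,p_N^{(2)}(v,w)^{1/2}=\ell^{-3/2}H(v,w)$. For given $(v,v_*)$ put
\[
G(w)=H(v+v_*-w,w).
\]
At a point $(v',v_*')$ of the collision sphere of $(v,v_*)$ we have
$H(v',v_*')=G(v_*')$ and $H(v_*',v')=G(v')$. By symmetry between the particles,
\begin{align}
D_N(F)&=(N-1)\int r_{12}^\gamma\,\phi(v_1)\,A_{12}\big[\phi(v_1)+\phi(v_2)\big]\,d\mu\notag\\
&=(N-1)\int_{|y|\le1}\int_{\R^3}r^\gamma\,G(v_*)
\big[A_{r,-\omega}G(v_*)+A_{r,\omega}G(v)\big]\,dv_*\,dy,\label{trial}
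\end{align}
where $v=v_0+\ell y$ and $v-v_*=r\omega$.

The functions $\sqrt{p_{N-1}}$ converge to $\sqrt{M_1}$ in $C^2_{\rm loc}$, and
their derivatives of order at most two have a common Gaussian bound. On the ball
$|v-v_0|\le\ell$ we have $T_v\to T$ uniformly, and $v/(N-1)$ and the derivatives
of $T_v$ tend to $0$. Consequently $|\partial^\alpha G(w)|\le Ce^{-c|w|^2}$ for
$|\alpha|\le2$, uniformly in $(N,y,v_*)$. For fixed $(y,v_*)$ we also have
\[
G\to h(y)\sqrt{M_T}\quad\text{in }C^2(\R^3),\qquad\omega\to e,\qquad r/|v_0|\to1 .
\]

By Lemma \ref{lem:flat}(i), the integrand in \eqref{trial} is at most
$Ce^{-c|v_*|^2}r^\kappa$ in absolute value for $r\ge1$, and at most
$Ce^{-c|v_*|^2}r^{\gamma+1}$ for $r\le1$. Since $\gamma+1>-3$, the region
$|v_*|\ge|v_0|/2$ contributes $O(e^{-cN})$. In the other region $r\ge|v_0|/3$, so
dominated convergence applies after division by $|v_0|^\kappa$. By (i) and (ii),
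and because $|v|\to\infty$,
\[
r^{-2s}A_{r,-\omega}G(v_*)\to h(y)\,\Lambda_e\sqrt{M_T}(v_*),\qquad
r^{-2s}A_{r,\omega}G(v)\to0 .
\]
With (iii) for $T'=T$ we obtain
\[
\frac{D_N(F)}{(N-1)(3Nx)^{\kappa/2}}\to\int\sqrt{M_T}\;\Lambda_e\sqrt{M_T}\,dv_*
=\beta\,(1-x)^{-s}.
\]
Taking the infimum over $x$ gives
\begin{equation}\label{upper}
\limsup_{N\to\infty}N^{-\kappa/2}\Delta_N^{\rm sym}\le C_* .
\end{equation}

\subsection{The lower bound}
Choose smooth functions $F=F_N$ with mean zero, norm one, and
$D_N(F)\le(1+1/N)\Delta_N$. By \eqref{upper} we have $D_N(F)\le CN^{\kappa/2}$. We
introduce the probability measure $\rho_N=F^2\mu$, and we set
\[
z_i=\frac{v_i}{\sqrt{3N}},\qquad f_V=\frac1N\sum_i\delta_{v_i}.
\]
Note that $\sum_i|z_i|^2=1$. Fix $\eps\in(0,1/2)$ and $\eta\in(0,1)$. Below,
$o(1)$ refers to the limit $N\to\infty$ with $\eps$ and $\eta$ fixed, and it is
uniform in $V$ and in the indices.
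\smallskip

\noindent{\bf Step 1.} We show that $\rho_N$ is mostly carried by states with a
fast particle. By Theorem \ref{th:coer},
\begin{equation}\label{fast}
\rho_N\big(\max_i|z_i|^2<2\eps\big)\le C(\log N+6\eps N)^{-\kappa/2}D_N(F)
\le C\eps^{-\kappa/2}+o(1),
\end{equation}
where $C$ does not depend on $\eps$.
\smallskip

\noindent{\bf Step 2.} We show that the bath is Maxwellian. The probability
measures on $\R^3$ with mean zero and second moment at most $3$ form a compact
metric space $\mathcal K$ for weak convergence. It contains every $f_V$, and also
$\mathcal M=\{M_T:0\le T\le1\}$. We claim that
\begin{equation}\label{bath}
\mathrm{dist}(f_V,\mathcal M)\to0\quad\text{in $\rho_N$-probability.}
\end{equation}

For orthogonal vectors $\xi,\zeta\in\R^3$ let
\[
\psi(v,v_*)=e^{\mathrm i(\xi\cdot v+\zeta\cdot v_*)}-e^{\mathrm i(\xi+\zeta)\cdot v}.
\]
Since $|\xi-\zeta|=|\xi+\zeta|$, this function has mean zero on every collision
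sphere. Write $\hat f$ for the characteristic function of $f\in\mathcal K$. The
functional
\[
Z(f)=\iint\psi\,df\,df=\hat f(\xi)\hat f(\zeta)-\hat f(\xi+\zeta)
\]
is continuous on $\mathcal K$. If $i,j,k,l$ are distinct, then
$\psi(v_i,v_j)\overline{\psi(v_k,v_l)}$ has integral zero against
$(P_{ij}F)^2\mu$. Its integral against $\rho_N$ therefore has modulus at most
\[
4\,\|F^2-(P_{ij}F)^2\|_{L^1(\mu)}\le8\,\|F-P_{ij}F\| .
\]
By Proposition \ref{prop:comp}, the average of $\|F-P_{ij}F\|^2$ over all pairs is
at most $CN^{-1-\kappa/2}D_N(F)\le C/N$. Expanding the square, we find
$\int|Z(f_V)|^2d\rho_N\le CN^{-1/2}$.

We apply this to a countable dense set of orthogonal pairs. Every limit point of
the laws of $f_V$ under $\rho_N$ is then carried by measures $f\in\mathcal K$ such
that
\[
\hat f(\xi+\zeta)=\hat f(\xi)\hat f(\zeta)\quad\text{whenever }\xi\perp\zeta .
\]
Such an $f$ is Maxwellian, by the following classical argument. Orthogonal
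components of the velocity are independent, so the covariance is $T\,\mathrm{Id}$
for some $T\in[0,1]$. Split $\xi$ repeatedly into two orthogonal vectors of equal
length. After $n$ rounds, $\hat f(\xi)$ is a product of $2^n$ values of $\hat f$ at
points of length $2^{-n/2}|\xi|$. Expanding $\hat f$ to second order at $0$ and
letting $n\to\infty$ gives $\hat f(\xi)=e^{-T|\xi|^2/2}$. This proves \eqref{bath}.
\smallskip

\noindent{\bf Step 3.} We bound $D_N$ from below by a potential. For smooth $f$
and smooth $W>0$ on $\Sp$, one has the standard ground state inequality
\begin{equation}\label{ground}
q(f)\ge\frac1{4\pi}\int_{\Sp}f^2\,\frac{AW}W\,d\sigma .
\end{equation}
It follows from $(f-f')^2\ge(f^2/W-f'^2/W')(W-W')$ in the Boltzmann case, where a
prime denotes the value at the second point. In the Landau case it follows from
$|\nabla f|^2\ge\nabla(f^2/W)\cdot\nabla W$.

Let $\chi:\R_+\to[0,1]$ be continuous, equal to $0$ on $[0,\eps]$ and to $1$ on
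$[2\eps,\infty)$. For $|z|\le2$ and $v\in\R^3$ define $T(z)=\max\{\eps,1-|z|^2\}$
and
\[
K(z,v)=\chi(|z|^2)\,(3|z|^2)^{\kappa/2}\,
\frac{\Lambda_{z/|z|}u_{T(z)}(v)}{\eta+u_{T(z)}(v)} .
\]
By Lemma \ref{lem:flat}(ii), the function $K$ is bounded and uniformly continuous,
and it tends to $0$ as $|v|\to\infty$, uniformly in $z$.

Fix a pair $(i,j)$. Write $r=r_{ij}$, $\omega=\omega_{ij}$, $z=z_i-z_j$ and
$T=T(z)$. Since $r^2=3N|z|^2$, both $\chi(|z|^2)$ and $T$ are constant on the
collision spheres. We apply \eqref{ground} on each of them, with
$W=\eta+u_T(v_i)+u_T(v_j)$. As $q\ge0$ and $0\le\chi\le1$, we get
\[
N^{-\kappa/2}\int r^\gamma F\,A_{ij}F\,d\mu\ge\int Y_{ij}\,d\rho_N,
\]
where
\[
Y_{ij}=\chi(|z|^2)\,(3|z|^2)^{\kappa/2}\;\frac{r^{-2s}A_{ij}W}W .
\]
We now have
\begin{align*}
Y_{ij}&=\chi(|z|^2)\,(3|z|^2)^{\kappa/2}\,
\frac{\Lambda_\omega u_T(v_i)+\Lambda_\omega u_T(v_j)}{\eta+u_T(v_i)+u_T(v_j)}+o(1)\\
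&=K(z,v_j)+K(-z,v_i)+o(1)\\
&=K(z_i,v_j)+K(z_j,v_i)+o(1).
\end{align*}
The first line is Lemma \ref{lem:flat}(ii), since $r^2\ge3\eps N$ where
$\chi\ne0$. For the second, one of the two velocities has length at least $r/2$,
so $u_T$ and $\Lambda_\omega u_T$ are $o(1)$ at that velocity. For the third, note
that $z-z_i=-v_j/\sqrt{3N}$. If $|v_j|\le N^{1/4}$ we use the uniform continuity
of $K$, and otherwise its decay. The other term is treated in the same way.

The quantities $Y_{ij}$, $K(z_i,v_j)$ and $K(z_j,v_i)$ all vanish unless $|z_i|^2$
or $|z_j|^2$ is at least $\eps/4$. For a given $V$ this leaves at most $4N/\eps$
pairs. So the sum of the errors, divided by $N$, is $o(1)$. The diagonal sum
$\frac1N\sum_iK(z_i,v_i)$ is also $o(1)$. Therefore
\begin{equation}\label{pot}
N^{-\kappa/2}D_N(F)\ge\int U\,d\rho_N-o(1),\qquad
U(V)=\sum_i\int K(z_i,v)\,f_V(dv).
\end{equation}
At most $1/\eps$ terms of $U$ are nonzero, so $|U|\le\|K\|_\infty/\eps$.
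\smallskip

\noindent{\bf Step 4.} We evaluate the potential. Let $|z|\le1$ and
$0\le T'\le1-|z|^2$, and put $T=T(z)\ge T'$. We have
\[
0\le\frac1{u_T}-\frac1{\eta+u_T}\le\sqrt\eta\;u_T^{-3/2},\qquad
\int u_T^{-3/2}\,dM_{T'}\le8 .
\]
For $z\ne0$, the definition of $C_*$ with $x=\min\{|z|^2,1-\eps\}$ gives
\[
\beta\,(3|z|^2)^{\kappa/2}\,T^{-s}\ge(1-\eps)^{-\kappa/2}C_* .
\]
By Lemma \ref{lem:flat}(iii) and the boundedness of $\Lambda_\omega u_T$, it
follows that
\begin{equation}\label{KM}
\int K(z,v)\,M_{T'}(dv)\ge m\,\chi(|z|^2),\qquad
m=(1-\eps)^{-\kappa/2}C_*-C_\eps\sqrt\eta .
\end{equation}
We take $\eta$ so small that $m>0$.

By \eqref{bath} there is a sequence $\delta_N\to0$ such that the sets
$O_N=\{V:\mathrm{dist}(f_V,\mathcal M)\le\delta_N\}$ satisfy $\rho_N(O_N)\to1$. We
claim that, uniformly for $V\in O_N$ and $1\le i\le N$,
\begin{equation}\label{Kf}
\int K(z_i,v)\,f_V(dv)\ge m\,\chi(|z_i|^2)-o(1).
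\end{equation}
Indeed, any sequence of such pairs $(V,i)$ with $N\to\infty$ has a subsequence
along which $z_i\to z$ and $f_V\to M_{T'}$. The nonnegative measures
$f_V-\frac1N\delta_{v_i}$ have the same limit, and their second moments are
$3(1-|z_i|^2)$. By lower semicontinuity, $T'\le1-|z|^2$. Along the subsequence,
the left side of \eqref{Kf} tends to the left side of \eqref{KM}. This proves the
claim.

We sum \eqref{Kf} over the at most $1/\eps$ indices with $|z_i|^2\ge\eps$. This
gives
\[
U\ge m\,\one_{\{\max_i|z_i|^2\ge2\eps\}}-o(1)\quad\text{on }O_N .
\]
Since $U$ is bounded uniformly in $N$, the estimates \eqref{pot} and \eqref{fast}
yield
\[
\liminf_{N\to\infty}N^{-\kappa/2}\Delta_N\ge m\,\big(1-C\eps^{-\kappa/2}\big).
\]
The right side tends to $C_*$ when first $\eta\to0$ and then $\eps\to0$. Together
with \eqref{upper} and $\Delta_N\le\Delta_N^{\rm sym}$, this proves both limits in
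Theorem \ref{th:asym}.

In the Coulomb case, $\kappa=-1$, $s=1$ and $\beta=1/2$. The maximum of
$\sqrt{3x}\,(1-x)$ on $(0,1)$ is $2/3$, attained at $x=1/3$. Hence $C_*=3/4$, and
the proof of Theorem \ref{th:asym} is complete.

\begin{thebibliography}{99}

\bibitem{Ag} S. Agmon, {\em Lectures on exponential decay of solutions of
second-order elliptic equations}, Princeton University Press, 1982.

\bibitem{AMUXY} R. Alexandre, Y. Morimoto, S. Ukai, C.-J. Xu and T. Yang, The
Boltzmann equation without angular cutoff in the whole space: I, Global existence
for soft potential, {\em J. Funct. Anal.} 262 (2012), 915--1010.

\bibitem{BBCG} D. Bakry, F. Barthe, P. Cattiaux and A. Guillin, A simple proof of
the Poincar\'e inequality for a large class of probability measures, {\em
Electron. Commun. Probab.} 13 (2008), 60--66.

\bibitem{BM} C. Baranger and C. Mouhot, Explicit spectral gap estimates for the
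linearized Boltzmann and Landau operators with hard potentials, {\em Rev. Mat.
Iberoamericana} 21 (2005), 819--841.

\bibitem{Caf} R. E. Caflisch, The Boltzmann equation with a soft potential I,
{\em Comm. Math. Phys.} 74 (1980), 71--95.

\bibitem{Cap} P. Caputo, On the spectral gap of the Kac walk and other binary
collision processes, {\em ALEA} 4 (2008), 205--222.

\bibitem{CCL03} E. A. Carlen, M. C. Carvalho and M. Loss, Determination of the
spectral gap for Kac's master equation and related stochastic evolution, {\em
Acta Math.} 191 (2003), 1--55.

\bibitem{CCL14} E. A. Carlen, M. C. Carvalho and M. Loss, Spectral gap for the Kac
model with hard sphere collisions, {\em J. Funct. Anal.} 266 (2014), 1787--1832.

\bibitem{CCL20} E. A. Carlen, M. C. Carvalho and M. Loss, Spectral gaps for
reversible Markov processes with chaotic invariant measures: the Kac process with
hard sphere collisions in three dimensions, {\em Ann. Probab.} 48 (2020),
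2807--2844.

\bibitem{CGL} E. A. Carlen, J. S. Geronimo and M. Loss, Determination of the
spectral gap in the Kac model for physical momentum and energy conserving
collisions, {\em SIAM J. Math. Anal.} 40 (2008), 327--364.

\bibitem{Ce} C. Cercignani, {\em The Boltzmann equation and its applications},
Springer, 1988.

\bibitem{FW} X. Feng and Z. Wang, Kac's program for the Landau equation,
arXiv:2506.14309.

\bibitem{FM} N. Fournier and S. Mischler, Propagation of chaos for the homogeneous
Boltzmann equation with moderately soft potentials, arXiv:2512.24065.

\bibitem{GS} P. T. Gressman and R. M. Strain, Global classical solutions of the
Boltzmann equation without angular cut-off, {\em J. Amer. Math. Soc.} 24 (2011),
771--847.

\bibitem{Guo} Y. Guo, The Landau equation in a periodic box, {\em Comm. Math.
Phys.} 231 (2002), 391--434.

\bibitem{J} E. Janvresse, Spectral gap for Kac's model of Boltzmann equation, {\em
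Ann. Probab.} 29 (2001), 288--304.

\bibitem{Kac} M. Kac, Foundations of kinetic theory, in {\em Proceedings of the
Third Berkeley Symposium on Mathematical Statistics and Probability}, vol.~III,
1956, 171--197.

\bibitem{KL} M. Kiessling and C. Lancellotti, On the master equation approach to
kinetic theory: linear and nonlinear Fokker--Planck equations, {\em Transport
Theory Statist. Phys.} 33 (2004), 379--401.

\bibitem{Ma} D. K. Maslen, The eigenvalues of Kac's master equation, {\em Math.
Z.} 243 (2003), 291--331.

\bibitem{Mo} C. Mouhot, Explicit coercivity estimates for the linearized Boltzmann
and Landau operators, {\em Comm. Partial Differential Equations} 31 (2006),
1321--1348.

\bibitem{MS} C. Mouhot and R. M. Strain, Spectral gap and coercivity estimates for
linearized Boltzmann collision operators without angular cutoff, {\em J. Math.
Pures Appl.} 87 (2007), 515--535.

\bibitem{SG} R. M. Strain and Y. Guo, Exponential decay for soft potentials near
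Maxwellian, {\em Arch. Ration. Mech. Anal.} 187 (2008), 287--339.

\bibitem{T} C. Tabary, Propagation of chaos for the Landau equation with very soft
and Coulomb potentials, arXiv:2506.15795.

\end{thebibliography}

\end{document}
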